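\documentclass{amsart}

\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Fqt}{\mathbb{F}_{q^2}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}

\title[Partial spreads of hermitian surfaces]
{Partial spreads of hermitian surfaces and Bogomolov's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a partial spread of $H(3,p^2)$, $p$ prime, has fewer than $\frac72p^2$ lines. This determines the order of magnitude of the largest partial spread, which was known to lie between $p^2$ and $p^3$. For every prime power $q$ we prove the bound $q^{5/2}+\frac12(q+1)$ for partial spreads of $H(3,q^2)$, which lowers the exponent of the known bounds in every characteristic. The same bounds hold for partial spread sets of $2\times2$ hermitian matrices and for partial ovoids of $Q^-(5,q)$. The proofs attach to a large partial spread an unstable vector bundle, and hence a foliation, on the hermitian surface.
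\end{abstract}
\maketitle

\section{Introduction}
\label{sect:intro}

The \emph{generators} of the hermitian polar space $H(2n-1,q^2)$ are the maximal totally isotropic subspaces of a non-degenerate hermitian form on $\Fqt^{2n}$, and a \emph{partial spread} is a set of generators no two of which have a point in common. A \emph{partial spread set} is a set of $n\times n$ hermitian matrices over $\Fqt$ whose non-zero elements and non-zero differences are all invertible. The largest partial spread has exactly one element more than the largest partial spread set \cite[Lemma 1]{GLSV}.

For odd $n$, the largest partial spread has size $q^n+1$, by a theorem of Vanhove \cite{Van09}. Gow, Lavrauw, Sheekey and Vanhove \cite{GLSV} showed that a partial spread set which is closed under addition has size at most $q^n$ for every $n$, and that for even $n$ there are larger non-additive ones. How much larger they can be has remained unknown, even for $n=2$.

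This paper treats the case $n=2$, where the generators are lines. We write $\mu(q)$ for the maximum size of a partial spread of $H(3,q^2)$. By duality \cite{PaTh}, this is also the maximum size of a \emph{partial ovoid}, that is, a set of pairwise non-collinear points, of the elliptic quadric $Q^-(5,q)$. The known constructions have order $q^2$, while for prime $q$ the known upper bounds have order $q^3$. We review these in Section \ref{sect:bound}.

We will regard a partial spread as a set of disjoint curves on an algebraic surface, as explained in Section \ref{sect:pre}. In Section \ref{sect:fol} we study foliations of this surface, and in Section \ref{sect:unstable} we show that every large partial spread gives rise to a foliation of small degree. In Section \ref{sect:bound} we deduce that
\[
\mu(q)\le q^{5/2}+\tfrac12(q+1)\quad\text{for every prime power $q$.}
\]
In Section \ref{sect:prime} we prove our main result, that
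\[
\mu(p)<\tfrac72p^2\quad\text{for every prime $p$.}
\]
Hence $\mu(p)$ has order $p^2$, and in this case dropping additivity gains only a constant factor. We end with the resulting bounds for elliptic quadrics of higher rank.

\section{Partial spreads and the hermitian surface}
\label{sect:pre}

Throughout, $q$ is a power of a prime $p$, and $S$ is the smooth surface
\[
X_0^{q+1}+X_1^{q+1}+X_2^{q+1}+X_3^{q+1}=0
\]
in $\PP^3$ over an algebraic closure of $\Fqt$. Its tangent plane at a point $x$ has equation $\sum x_i^qX_i=0$. Its $\Fqt$-rational points are the points of $H(3,q^2)$.

By a \emph{line} we will mean a generator of $H(3,q^2)$, regarded as a curve on $S$. Two distinct lines can meet only in a rational point, so the lines of a partial spread are disjoint curves on $S$. Each line has $q^2+1$ rational points. Each rational point lies on $q+1$ lines, and these form the intersection of $S$ with the tangent plane at that point. No three lines form a triangle. See \cite{PaTh} for these facts.

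We refer to \cite[Chapter V and Appendix A]{Har} for intersection theory on surfaces. Let $h$ be the class of a plane section of $S$. We will use the Hodge index theorem in the following forms, for divisors $A$ and $B$ with rational coefficients.
\begin{itemize}
\item[(H1)] If $A^2>0$, then $A^2B^2\le (A\cdot B)^2$.
\item[(H2)] If $A^2$, $B^2$, $A\cdot h$ and $B\cdot h$ are positive, then $A\cdot B>0$.
\item[(H3)] If $A^2=0$, $A\cdot h\ne0$ and $A\cdot B=0$, then $B^2\le0$.
\end{itemize}

A subsheaf is \emph{saturated} if the quotient is torsion-free. A saturated rank one subsheaf of a rank two vector bundle $G$ on $S$ is a line bundle $\cO(A)$. The inclusion vanishes on a finite subscheme $Z$, the quotient is $\cI_Z\otimes\cO(c_1(G)-A)$, and
\begin{equation}\label{eqn:c2}
c_2(G)=A\cdot(c_1(G)-A)+\operatorname{length}Z.
\end{equation}

Let $\cV$ be the kernel of the surjection $\cO_S^4\to\cO(qh)$ given by $v\mapsto\sum v_iX_i^q$. Its fibres are the vector spaces underlying the tangent planes of $S$. It contains the tautological line bundle $\cO(-h)$, and we define
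\[
E:=\cV/\cO(-h).
\]
By the Euler sequence, $E$ is the twisted tangent bundle $T_S\otimes\cO(-h)$. Explicitly, if $\partial$ is a local vector field and $x\in\cO_S^4$ is a local generator of $\cO(-h)$, then $\partial\otimes x$ corresponds to the class of $\partial x$.

We record the numerical facts that we will need.

\begin{lemma}\label{lem:numbers}
We have $h^2=q+1$, $K_S=(q-3)h$, $c_1(E)=(1-q)h$ and $c_2(E)=q^3+1$. For every line $L$ we have $h\cdot L=1$ and $L^2=1-q$, and there is an exact sequence
\begin{equation}\label{eqn:normal}
0\to\cO_L(1)\to E|_L\to\cO_L(-q)\to0,
\end{equation}
in which the subbundle is $T_L\otimes\cO(-h)$.
\end{lemma}

\begin{proof}
The values of $K_S$ and $L^2$ follow from the adjunction formula. The total Chern class of $E$ is
\[
(1-h)^{-1}(1+qh)^{-1}=1+(1-q)h+(q^2-q+1)h^2.
\]
Sequence (\ref{eqn:normal}) is the normal bundle sequence of $L$ in $S$, twisted by $\cO(-h)$.
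\end{proof}

\section{Foliations and invariant lines}
\label{sect:fol}

A \emph{foliation} of $S$ is a saturated rank one subsheaf $\cO(-P)\subset E$, or equivalently the subsheaf $\cT=\cO(h-P)$ of $T_S$. We call $P$ its \emph{class}. The points where the inclusion vanishes are its \emph{singular points}. At every other point the foliation determines a tangent direction. By (\ref{eqn:c2}) and Lemma \ref{lem:numbers}, the number of singular points is at most
\begin{equation}\label{eqn:z}
z(P):=q^3+1-(q-1)P\cdot h+P^2.
\end{equation}

\begin{lemma}\label{lem:degree}
The class $P$ of any foliation satisfies $P\cdot h\ge q^2-1$.
\end{lemma}

\begin{proof}
Let $x$ be a non-singular point of the foliation. Choose a point $y\notin S$ in the tangent plane at $x$, such that the direction from $x$ to $y$ is not that of the foliation. The plane $\sum y_i^{1/q}X_i=0$ contains $x$. It is not tangent to $S$, since tangency at $a$ would give $y=(a_i^{q^2})\in S$. Hence it meets $S$ in a smooth, and so irreducible, plane curve $C$.

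On $C$ we have $\sum y_iX_i^q=0$, so the constant vector $y$ is a section of $\cV|_C$, and gives a section of $E|_C$. Its exterior product with the inclusion $\cO(-P)\to E$ is a section of $\cO(P-(q-1)h)|_C$ which does not vanish at $x$. Therefore $(P-(q-1)h)\cdot h\ge0$.
\end{proof}

The following fact is standard.

\begin{lemma}\label{lem:connection}
If a line bundle on a line admits a connection, then its degree is divisible by $p$.
\end{lemma}

\begin{proof}
Let $u$ be a non-zero rational section, and write $\nabla u=\alpha\otimes u$. The residue of $\alpha$ at a point is the order of $u$ at that point, reduced modulo $p$, and the residues have sum zero.
\end{proof}

A line $L$ is \emph{invariant} under a foliation if the map $\cO(-P)|_L\to\cO_L(-q)$ obtained from (\ref{eqn:normal}) is zero. The second part of the next lemma is a special case, modulo $p$, of the index theorem of Camacho and Sad \cite{CaSa}. We give a direct proof.

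\begin{lemma}\label{lem:lines}
Let $P$ be the class of a foliation, and let $L$ be a line. If $L$ is not invariant, then $P\cdot L\ge q$. If $L$ is invariant, then $L$ contains a singular point, and $P\cdot L\ge0$.
\end{lemma}

\begin{proof}
The first statement follows by comparing degrees. If $L$ is invariant, then we obtain a non-zero map $\cO(-P)|_L\to\cO_L(1)$. It has $P\cdot L+1$ zeros, counted with multiplicity, and these are the singular points on $L$. It remains to show that there is at least one zero.

Suppose not. Then $\cT|_L=T_L$. Local sections of $\cT$ are derivations which preserve the ideal $\cI$ of $L$, and so act on $\cI/\cI^2$. Those in $\cI\cT$ act as zero. Hence $T_L=\cT/\cI\cT$ acts on $\cI/\cI^2$, and this action is a connection. But $\cI/\cI^2$ has degree $-L^2=q-1$, which contradicts Lemma \ref{lem:connection}.
\end{proof}

We next consider the points where the leaves of a foliation have an inflection. For foliations of the plane these form a classical divisor, see \cite{Per}.

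\begin{lemma}\label{lem:inflection}
Let $P$ be the class of a foliation. Then $\cO(3P-qh)$ has a non-zero global section, or $p$ divides $P\cdot L$ for every line $L$.
\end{lemma}

\begin{proof}
We work on the complement $U$ of the set of singular points. Let $\cL\subset\cV$ be the preimage of $\cO(-P)$, and let $\cN=\cV/\cL$. On $U$ these are vector bundles, and $\cN\cong\cO(P-(q-1)h)$.

Let $x$ be a local generator of $\cO(-h)$ and $\partial$ a local vector field. Since $\partial(x_i^q)=0$, the equation $\sum v_ix_i^q=0$ implies $\sum(\partial v_i)x_i^q=0$. Thus $\cV$ is closed under differentiation, and we can define an $\cO_U$-bilinear map
\[
\beta:T_U\times\cL\to\cN,\qquad \beta(\partial,v)=\partial v \bmod \cL.
\]
On $T_U\otimes\cO(-h)=E$ it is the quotient map $E\to\cN$. In particular $\beta$ vanishes on $\cT\times\cO(-h)$, and so induces a map
\[
\kappa:\cT\otimes\cO(-P)\to\cN.
\]
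This is a section of $\cO(3P-qh)$ over $U$. It extends to $S$, because $S$ is smooth and $S\setminus U$ is finite. So we may assume that $\kappa=0$.

Then $\beta$ vanishes on $\cT\times\cL$, and induces a map from $\cL$ to the line bundle $\mathcal{H}om(T_U/\cT,\cN)$. The restriction of this map to $\cO(-h)$ is an isomorphism. If $\cY$ denotes its kernel, we therefore have
\[
\cL=\cO(-h)\oplus\cY,\qquad \cY\cong\cO(-P).
\]
For a local section $v$ of $\cY$ we have $\partial v\in\cL$ for every $\partial$. Taking the component of $\partial v$ in $\cY$ defines a connection on $\cO(-P)|_U$. In a local trivialisation of $\cO(-P)$, this connection is given by a $1$-form which is regular outside a finite set, and hence regular. So the connection extends to $S$. We restrict it to a line and apply Lemma \ref{lem:connection}.
\end{proof}

\section{Unstable vector bundles}
\label{sect:unstable}

A rank two bundle $G$ on $S$ is \emph{unstable} if it has a saturated subsheaf $\cO(A)$ such that $\delta:=2A-c_1(G)$ satisfies $\delta\cdot h>0$. By (\ref{eqn:c2}) we then have
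\begin{equation}\label{eqn:delta}
\delta^2\ge c_1(G)^2-4c_2(G).
\end{equation}
In characteristic zero, Bogomolov's inequality says that $G$ is unstable whenever the right hand side is positive. We will use the following version in characteristic $p$, where $F$ denotes the absolute Frobenius morphism of $S$.

\begin{theorem}[{\cite[Theorem 1]{SB}, \cite[Theorem 3.2]{Lan}}]\label{thm:bog}
If $G$ is a rank two vector bundle with $c_1(G)^2>4c_2(G)$, then $(F^e)^*G$ is unstable for some $e\ge0$.
\end{theorem}

Now let $D$ be a partial spread of $H(3,q^2)$ of size $N$. We also write $D$ for the sum of its lines, and we put
\[
W:=(q-1)h+D.
\]
Since the lines of $D$ are disjoint, Lemma \ref{lem:numbers} gives $W\cdot L=0$ for all $L\in D$. Hence $W^2=(q-1)W\cdot h$. For the rest of the paper we use the notation
\[
w:=W^2=(q-1)(q^2-1+N),\qquad c:=q^3+1-N,\qquad b:=(q-1)^2(q+1).
\]

Using (\ref{eqn:normal}), we define a rank two vector bundle $E_D$ by the exact sequence
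\[
0\to E_D\to E\to\bigoplus_{L\in D}\cO_L(-q)\to0.
\]
Up to the twist by $\cO(-h)$, it is the bundle of vector fields tangent to every line of $D$.

\begin{lemma}\label{lem:chern}
We have $c_1(E_D)=-W$ and $c_2(E_D)=c$.
\end{lemma}

\begin{proof}
As a sheaf on $S$, $\cO_L(-q)$ has first Chern class $L$, and second Chern character $-q-\frac12L^2=-\frac12(q+1)$. Hence $c_1(E_D)=c_1(E)-D=-W$. In passing from $E$ to $E_D$, the number $\frac12c_1^2-c_2$ increases by $\frac12(q+1)N$, while $\frac12c_1^2$ increases by $\frac12(q-1)N$. So $c_2$ decreases by $N$.
\end{proof}

We now show that for large $N$ the bundle $E_D$ is itself unstable. The descent step follows Shepherd-Barron \cite{SB}, and the Hodge index theorem is then applied as in Reider's method \cite{Rei}.

\begin{lemma}\label{lem:main}
Suppose $p^2(w-4c)>b$. Then $S$ has a foliation of class $P$ such that the number $s:=P\cdot W/w$ satisfies
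\[
\frac bw\le s<\frac12\qquad\text{and}\qquad s(1-s)\le\frac cw.
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:bog} and Lemma \ref{lem:chern}, there is a least $e\ge0$ such that $G=(F^e)^*E_D$ is unstable. Let $\cO(A)\subset G$ and $\delta$ be as in the definition of instability. By (\ref{eqn:delta}),
\begin{equation}\label{eqn:deltalower}
\delta^2\ge p^{2e}(w-4c)>0.
\end{equation}

Suppose $e\ge1$. Then $G=F^*G'$, where $G'$ is not unstable, and $G$ carries a canonical connection. By Cartier descent \cite[Theorem 5.1]{Katz}, a subsheaf preserved by this connection is the pull-back of a subsheaf of $G'$. Hence $\cO(A)$ is not preserved. The connection therefore induces a non-zero $\cO_S$-linear map $\cO(A)\to (G/\cO(A))\otimes\Omega_S$, and so a non-zero map $\cO(\delta)\to\Omega_S$.

The bundle $\Omega_S(2h)$ is generated by global sections, since $\Omega_{\PP^3}(2)$ is. On a general plane section its quotients thus have non-negative degree, which gives
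\[
(\delta+2h)\cdot h\le(K_S+4h)\cdot h.
\]
So $0<\delta\cdot h\le q^2-1$, and (H1) yields $\delta^2\le(q^2-1)^2/(q+1)=b$. This contradicts (\ref{eqn:deltalower}) and the hypothesis.

Therefore $e=0$ and $\delta=2A+W$. Let $\cO(-P)$ be the saturation of $\cO(A)$ in $E$. These two sheaves agree outside $D$, and $W\cdot L=0$ for all $L\in D$, so $A\cdot W=-P\cdot W=-sw$. By (H2) we have $\delta\cdot W>0$, that is, $s<\frac12$. By (\ref{eqn:c2}) and (H1),
\[
c\ge A\cdot(-W-A)=sw-A^2\ge sw-s^2w.
\]
Finally, Lemmas \ref{lem:degree} and \ref{lem:lines} give $sw=(q-1)P\cdot h+P\cdot D\ge b$.
\end{proof}

\section{An upper bound for partial spreads of $H(3,q^2)$}
\label{sect:bound}

Thas \cite{Thas92} proved that $\mu(q)\le q^3-q^2+q+1$, and this bound was recovered from the association scheme of hermitian matrices in \cite{GLSV}. De Beule, Klein, Metsch and Storme \cite{DKMS} lowered it to $(q^3+q+2)/2$. Using $p$-ranks, Ihringer, Sin and Xiang \cite{ISX} showed that
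\[
\mu(p^t)\le\left(\frac{2p^3+p}{3}\right)^t+1.
\]
As a power of $q$, this has exponent $\log_26=2.58\ldots$ for $p=2$, and the exponent increases to $3$ with $p$. In the other direction,
\begin{equation}\label{eqn:lower}
\mu(q)\ge\tfrac12(3q^2-q)+1
\end{equation}
for all $q$, by a construction attributed to Thas in \cite{ACE}; see also \cite{Bro,Coo}.

Lemma \ref{lem:main} leads to the following bound, which is smaller than each of the upper bounds above for all $q\ge4$.

\begin{theorem}\label{thm:general}
For every prime power $q$, a partial spread of $H(3,q^2)$ has size at most
\[
q^{5/2}+\tfrac12(q+1).
\]
\end{theorem}

\begin{proof}
Suppose that the size $N$ is larger. We have $q+3\ge2\sqrt{3q}$, and so $4(q+3)q^{5/2}>\frac{27}2q^3$. Hence
\begin{align*}
4(w-4c)-b&=4(q+3)N-(13q^3+3q^2+3q+13)\\
&>\tfrac12q^3-q^2+5q-7>0,
\end{align*}
and Lemma \ref{lem:main} applies. The function $s(1-s)$ is increasing for $s\le\frac12$, so
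\[
\frac bw\left(1-\frac bw\right)\le\frac cw,
\]
or equivalently $(b-c)w\le b^2$. As $b-c=N-q^2-q$, this reads
\[
(N-q^2-q)(N+q^2-1)\le(q-1)^3(q+1)^2,
\]
which simplifies to $N(N-q-1)\le(q^2-1)(q^3+1)$. Therefore
\[
\left(N-\tfrac12(q+1)\right)^2\le q^5-q^3+q^2-1+\tfrac14(q+1)^2<q^5,
\]
a contradiction.
\end{proof}

\begin{remark}
The idea of bounding the number of disjoint lines by an inequality between Chern classes is due to Miyaoka \cite{Miy}. He showed that a smooth complex surface of degree $d\ge4$ in $\PP^3$ contains at most $2d(d-2)$ disjoint lines. For $d=q+1$ this would read $\mu(q)\le2(q^2-1)$. That inequality is false, as $\mu(7)\ge98$ and $\mu(11)\ge258$ (see Remark \ref{rem:small}), so Miyaoka's theorem does not carry over to $S$.
\end{remark}

\section{Partial spreads of $H(3,q^2)$ for $q$ prime}
\label{sect:prime}

When $q$ is prime, the second alternative in Lemma \ref{lem:inflection} says that $q$ divides $P\cdot L$ for every line $L$. We will show that a foliation of small degree with this property has few singular points. Since $h$ is a sum of $q+1$ lines, the property implies that $q$ also divides $P\cdot h$.

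\begin{lemma}\label{lem:local}
Let $P$ be a divisor such that $q$ divides $P\cdot M$ for every line $M$. Fix a line $L$, and write $P\cdot L=qa$, $P\cdot(h-L)=qk$ and $j=|k-q|$. Then
\[
P^2\le 2qak+(q-1)k^2-(q^2+1)j(q-j).
\]
\end{lemma}

\begin{proof}
For $1\le i\le q^2+1$, let $M_{i1},\dots,M_{iq}$ be the lines other than $L$ through the $i$-th rational point of $L$. Their sum has class $h-L$. Any two of them meet, and they are disjoint from the lines $M_{i'l}$ with $i'\ne i$. Write $P\cdot M_{il}=qg_{il}$, so that the $g_{il}$ are integers with $\sum_lg_{il}=k$. Put
\[
\epsilon_{il}=g_{il}-\frac kq,\qquad V=\sum_{i,l}\epsilon_{il}M_{il},\qquad \nu=q\sum_{i,l}\epsilon_{il}^2.
\]
Since $\sum_l\epsilon_{il}=0$ for each $i$, we have $V\cdot L=V\cdot h=0$ and $V\cdot M_{il}=-q\epsilon_{il}$. Hence $V^2=-\nu$ and $P\cdot V=\nu$.

By Lemma \ref{lem:numbers}, $(h-L)^2=0$ and $(h-L)\cdot L=(h-L)\cdot h=q$. So $P-kL+V$ is orthogonal to $h-L$, and (H3) gives
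\[
0\ge(P-kL+V)^2=P^2-2qak-(q-1)k^2+\nu.
\]
Because the $g_{il}$ are integers, $\sum_l(g_{il}-1)^2\ge|\sum_l(g_{il}-1)|=j$. Therefore
\[
q\sum_l\epsilon_{il}^2=q\sum_l(g_{il}-1)^2-j^2\ge j(q-j)
\]
for each $i$, and $\nu\ge(q^2+1)j(q-j)$.
\end{proof}

\begin{lemma}\label{lem:few}
Let $P$ be the class of a foliation such that $q$ divides $P\cdot L$ for every line $L$, and suppose $P\cdot h=qm$ with $m\le2q-3$. Then a partial spread contains at most $2q^2-q+1$ lines $L$ with $P\cdot L=0$.
\end{lemma}

\begin{proof}
We may assume that there is such a line. By Lemma \ref{lem:lines}, each of them is invariant and contains a singular point. As they are disjoint, it suffices to show that $z(P)\le2q^2-q+1$. By Lemma \ref{lem:degree}, the integer $m$ is at least $q$.

Suppose first that $m=q$. For the lines $L$ through a fixed rational point, the integers $P\cdot L/q$ are non-negative and have sum $q$. So one of them, say $a$, satisfies $1\le a\le q$. Lemma \ref{lem:local}, with $k=q-a$ and $j=a$, gives
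\[
P^2\le q(q-1)(q-a)(1-a)\le0.
\]
Hence $z(P)\le q^2+1$ by (\ref{eqn:z}).

Suppose now that $m=q+j$ with $1\le j\le q-3$. We apply Lemma \ref{lem:local} to a line with $a=0$, so that $k=m$. By (\ref{eqn:z}),
\begin{align*}
z(P)&\le q^3+1+(q-1)j(q+j)-(q^2+1)j(q-j)\\
&=2q^2-q+1-q(j-1)\left((q-1)^2-(q+1)j\right).
\end{align*}
The last factor is positive for $j\le q-3$, and the lemma follows.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:prime}
Let $q\ge7$ be prime. Then a partial spread of $H(3,q^2)$ has size at most
\[
(q^2-1)\,\frac{7q^2-6q+9}{2q^2+6q-9}.
\]
\end{theorem}

\begin{proof}
Put $\sigma=q/(3q-3)$, and note that $\sigma<\frac25$. Suppose that the size $N$ exceeds the stated bound. This is equivalent to
\[
9(q-1)(q^3+1-N)<q(2q-3)(q^2-1+N),
\]
that is, to $c<\sigma(1-\sigma)w$. In particular $c<\frac6{25}w$, which can be written as
\begin{equation}\label{eqn:big}
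(6q+19)N>19q^3+6q^2+6q+19.
\end{equation}
Also $q^2(w-4c)>q^2w/25>b$. So Lemma \ref{lem:main} provides a foliation of class $P$ with $0<s<\frac12$ and $s(1-s)\le c/w<\sigma(1-\sigma)$. It follows that $s<\sigma$, and that
\begin{equation}\label{eqn:PW}
(q-1)P\cdot h+P\cdot D=sw\le\frac c{1-s}<\frac53c.
\end{equation}

The divisor $W$ has intersection number zero with the lines of $D$, and positive intersection number with every other irreducible curve. But
\[
(3P-qh)\cdot W=3sw-\frac{qw}{q-1}=3(s-\sigma)w<0.
\]
Hence $\cO(3P-qh)$ has no non-zero section. As $q$ is prime, Lemma \ref{lem:inflection} shows that $q$ divides $P\cdot L$ for every line $L$. Write $P\cdot h=qm$, where $m\ge q$ by Lemma \ref{lem:degree}.

By (\ref{eqn:big}) we have $N>2q^2$, and so $c<q^2(q-1)$. Since $P\cdot D\ge0$, inequality (\ref{eqn:PW}) gives $m<\frac53q<2q-2$. By Lemma \ref{lem:few}, at most $2q^2-q+1$ lines $L\in D$ have $P\cdot L=0$. By Lemma \ref{lem:lines} and divisibility, all the others have $P\cdot L\ge q$. Using (\ref{eqn:PW}) again, we find
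\[
q\left(N-(2q^2-q+1)\right)\le P\cdot D<\tfrac53(q^3+1-N)-(q-1)q^2,
\]
and thus
\begin{equation}\label{eqn:small}
(3q+5)N<8q^3+3q+5.
\end{equation}
This implies $N<\frac83q^2$. On the other hand, subtracting twice (\ref{eqn:small}) from (\ref{eqn:big}) gives $9N>3q^2(q+2)$, and so $N>3q^2$. This contradiction proves the theorem.
\end{proof}

\begin{corollary}\label{cor:order}
For every prime $p$,
\[
\tfrac12(3p^2-p)+1\le\mu(p)<\tfrac72p^2.
\]
In particular, the largest partial spread sets of $2\times2$ hermitian matrices over $\mathbb{F}_{p^2}$, and the largest partial ovoids of $Q^-(5,p)$, have size of order $p^2$.
\end{corollary}

\begin{proof}
The lower bound is (\ref{eqn:lower}). The upper bound follows from Theorem \ref{thm:general} for $p\le5$, and from Theorem \ref{thm:prime} for $p\ge7$.
\end{proof}

A known counting argument, see \cite{Kle}, carries these bounds to higher rank.

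\begin{corollary}
Let $r\ge2$. A partial ovoid of $Q^-(2r+1,q)$ has at most $q^{r+1/2}+\frac12(q+1)q^{r-2}$ points, and fewer than $\frac72q^r$ points if $q$ is prime.
\end{corollary}

\begin{proof}
Let $\mu_r$ be the maximum size of such a partial ovoid, so that $\mu_2=\mu(q)$. For $r\ge3$, fix two points of a partial ovoid $O$ of size $\mu_r$. The points collinear with both form a quadric $Q^-(2r-1,q)$, which has $(q^r+1)(q^{r-1}-1)/(q-1)$ points. Projecting from any one of these shows that it is collinear with at most $\mu_{r-1}-2$ further points of $O$. Each further point of $O$ is collinear with the $(q^{2r-2}-1)/(q-1)$ points of a parabolic section of this quadric. Hence
\[
(q^{r-1}+1)(\mu_r-2)\le(q^r+1)(\mu_{r-1}-2),
\]
and so $\mu_r\le q\mu_{r-1}$. Now apply Theorem \ref{thm:general} and Corollary \ref{cor:order}.
\end{proof}

When $r$ is large compared with $p$, the $p$-rank bound of Blokhuis and Moorhouse \cite{BlMo} is stronger.

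\begin{remark}\label{rem:small}
The value of $\mu(q)$ is known for $q\le5$. For the next odd values of $q$, the table compares Theorems \ref{thm:general} and \ref{thm:prime} with the bounds listed in \cite{MeZu}. The lower bounds for $q\ge9$ are due to Lansdown \cite{Lans}.
\[
\begin{array}{l|cccc}
q&7&9&11&13\\ \hline
\text{largest known example}&98&148&258&330\\
\text{new upper bound}&113&248&317&459\\
\text{earlier upper bound}&176&361&672&1106
\end{array}
\]
\end{remark}

\begin{remark}
For non-prime $q$ we have not determined the order of $\mu(q)$, which lies between $q^2$ and $q^{5/2}$. The obstacle is that Lemma \ref{lem:inflection} gives divisibility by $p$, whereas Lemma \ref{lem:few} requires divisibility by $q$. Our arguments are also specific to surfaces, and give no new bound for $H(2n-1,q^2)$ with $n\ge4$ even.
\end{remark}

\end{document}
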